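# Uniqueness of the Gibbs measure for one-dimensional long-range spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a spin glass chain with independent, centred couplings of size $|i-j|^{-\alpha}$ almost surely has a single Gibbs measure at every positive temperature whenever $\alpha>1$. Boundary conditions may depend on the couplings. This was known for $\alpha>3/2$ and it fails at $\alpha=1$. The proof combines a coupling on a sequence of small sets with a self-improving entropy estimate. We also find the exponent at which the worst boundary condition is forgotten.

## 1 Introduction

The long-range Ising spin glass on $\mathbb Z$ is given by the formal Hamiltonian
$$
-\sum_{i<j}\frac{\xi_{ij}}{|i-j|^{\alpha}}\,\sigma_i\sigma_j,\qquad \sigma_i\in\{-1,1\},\tag{1}
$$
where the $\xi_{ij}$ are independent, identically distributed and centred. We ask for which $\alpha$ it has exactly one Gibbs measure.

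For the ferromagnet $\xi_{ij}\equiv1$ the answer is classical. If $\alpha>2$, the interaction across any point of the line is bounded, and this gives uniqueness at all temperatures [1, 14]. If $1<\alpha<2$, there is a phase transition [4].

Random signs produce cancellations, and the threshold for (1) is expected to be $\alpha=1$, see [13]. Khanin [12] proved almost sure uniqueness for $\alpha>3/2$. This is the limit of arguments based on bounded interaction: for two intervals of length $r$ at distance $r$, the most favourable configurations interact with energy of order $r^{3/2-\alpha}$.

Van Enter and van Hemmen [7] observed that the surface *free* energy remains finite for all $\alpha>1$. In that range, Campanino, Olivieri and van Enter [3] proved that boundary conditions chosen *independently of the couplings* lead almost surely to the same limit. This property is called weak uniqueness [6].

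Weak uniqueness does not imply uniqueness [2]. Indeed, for $1/2<\alpha\le1$ the model (1) is weakly unique at high temperature [8], yet Gandolfi, Newman and Stein [9] constructed uncountably many Gibbs states at every temperature, using boundary conditions that depend on the couplings. To our knowledge it has remained open whether additional Gibbs measures exist for $1<\alpha\le3/2$.

We show that they do not. Our result needs only second moments and allows arbitrary compact spins and external fields. When the size of the couplings decreases with the distance, our condition is exactly complementary to that of [9].

The strategy comes from the work of Gerencsér and Rásonyi [11] on Markov chains in random environments. They dispense with Doeblin's condition by coupling on each member of an increasing sequence of small sets. The chain only has to lie in these sets with high probability at each single time, so no return times are analysed. Bounded interaction is the Doeblin condition of statistical mechanics, and we replace it in the same way, by the level sets of a boundary energy. Earlier criteria in a similar spirit are found in [1].

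The main difficulty is to show that this energy is tight under *every* Gibbs measure. We use two inequalities. The relative entropy with respect to free boundary conditions is at most the boundary energy. The boundary energy, in turn, is at most of the order of the square root of such entropies, taken at all scales. Together they force both quantities to be bounded. The second inequality is of the type used in [15] to control selection bias in statistics.

Section 2 states Theorems 2.3 and 2.5. Section 3 contains two coupling constructions, one for general specifications and one for blocks of spins. The proofs are completed in Section 4.

## 2 Results

We write $m(f)$ for $\int f\,dm$ and $\operatorname{Ent}(m\mid m_0)$ for relative entropy. The total mass of the minimum of two probabilities is denoted by $|m\wedge m'|$. The symbols $P$ and $E$ refer to the probability space carrying the couplings.

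Let $\mathcal S$ be a compact metric space and $\Omega:=\mathcal S^{\mathbb Z}$. Fix probabilities $\lambda_i$, $i\in\mathbb Z$, on $\mathcal S$. For $i<j$, fix a continuous function $\varphi_{ij}=\varphi_{ji}:\Omega\to[-1,1]$ that depends only on $(\sigma_i,\sigma_j)$. The couplings are real random variables $J_{ij}=J_{ji}$.

**Assumption 2.1.** *The $J_{ij}$, $i<j$, are independent, $E[J_{ij}]=0$ and $E[J_{ij}^2]\le c_{j-i}^2$, where the numbers $c_r\ge0$ satisfy*
$$
A:=\sum_{k\ge0}a_k<\infty,\qquad a_k:=\Big(\sum_{2^k\le r<2^{k+1}}r\,c_r^2\Big)^{1/2}.
$$

The Cauchy–Schwarz inequality gives $\sum_rc_r\le A$. Hence, almost surely, $\sum_j|J_{ij}|<\infty$ for every $i$. We always work on this event.

**Example 2.2.** If $c_r$ is non-increasing, then $a_k\le\sqrt2\,2^kc_{2^k}$. In this case $A<\infty$ is equivalent to $\sum_rc_r<\infty$. For $c_r=r^{-\alpha}$ with $\alpha>1$, the $a_k$ decrease geometrically. Ising, Potts and vector spin glasses are all covered, and external fields can be absorbed in the $\lambda_i$.

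For a finite set $I\subset\mathbb Z$ and a set $I'$ disjoint from it, put
$$
H_I:=\sum_{i,j\in I,\ i<j}J_{ij}\varphi_{ij},\qquad W_{I,I'}:=\sum_{i\in I,\ j\in I'}J_{ij}\varphi_{ij},\qquad W_I:=W_{I,\mathbb Z\setminus I}.
$$
Let $\beta\ge0$ be the inverse temperature. The *free measure* $\nu_I=\nu_I^\beta$ is the probability on $\mathcal S^I$ proportional to $e^{\beta H_I}\prod_{i\in I}\lambda_i$. For a boundary condition $\tau\in\Omega$, set
$$
\gamma_I^\tau(d\sigma):=\frac{e^{\beta W_I(\sigma,\tau)}}{Z_I(\tau)}\,\nu_I(d\sigma).
$$
Here $(\sigma,\tau)$ equals $\sigma$ on $I$ and $\tau$ elsewhere, and $Z_I(\tau)$ is the normalizing constant.

A probability $\mu$ on $\Omega$ is a *Gibbs measure* if, for every finite $I$, the conditional law of the spins in $I$ given the others is $\gamma_I^\tau$. The set $\mathcal G_\beta$ of Gibbs measures is non-empty by compactness, see Chapter 4 of [10]. We write $\mu_I$ for the marginal of $\mu$ on $I$.

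The following theorem is our main result.

**Theorem 2.3.** *Let Assumption 2.1 hold.*

*(a) For each $\beta\ge0$, the set $\mathcal G_\beta$ is almost surely a singleton.*

*(b) If also $\sum_k\sqrt k\,a_k<\infty$, then, almost surely, $\mathcal G_\beta$ is a singleton for all $\beta\ge0$ simultaneously.*

In particular, (b) applies to (1) whenever $\alpha>1$ and $E[\xi_{ij}^2]<\infty$.

**Remark 2.4.** Consider Ising spins with $J_{ij}=c_{|i-j|}\xi_{ij}$, where the $\xi_{ij}$ are independent and identically distributed with mean $0$ and variance $1$. Let $\sum c_r^2<\infty$ and $\beta>0$. It is proved in [9] that, if $\sum c_r=\infty$, there are almost surely uncountably many ground states, each with a Gibbs state supported on its finite modifications. (The local fields are then not absolutely convergent, and Gibbs states are understood as in [9].) Thus, for non-increasing $c_r$, *uniqueness holds if and only if $\sum_rc_r<\infty$.*

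Under stronger hypotheses on the model we can also measure the influence of the worst boundary condition. The Ising model (1) corresponds to $\mathcal S=\{-1,1\}$, uniform $\lambda_i$, $\varphi_{ij}=\sigma_i\sigma_j$ and $J_{ij}=\xi_{ij}|i-j|^{-\alpha}$.

**Theorem 2.5.** *Consider (1) with $\alpha>1$ and $\beta>0$. Let the $\xi_{ij}$ be symmetric, not identically zero, and such that $E[e^{t\xi_{ij}}]\le e^{t^2/2}$ for all $t\in\mathbb R$. There is $c>0$, and for each $\varepsilon>0$ there is $C_\varepsilon$, such that*
$$
c\,L^{1-\alpha}\le E\Big[\sup_{\tau\in\Omega}\big|\gamma^\tau_{[-L,L]}(\sigma_0)\big|\Big]\le C_\varepsilon L^{1-\alpha+\varepsilon},\qquad L\ge1 .
$$

Gaussian and $\pm1$ couplings satisfy these conditions. We do not determine whether $\varepsilon$ can be taken to be $0$.

## 3 Coupling constructions

### 3.1 Specifications

In this subsection $\beta$ and the couplings are frozen, with $\sum_j|J_{ij}|<\infty$ for all $i$.

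**Assumption 3.1.** *There are finite sets $\Lambda_k\uparrow\mathbb Z$, Borel sets $\mathcal X_{k,n}\subset\Omega$ and numbers $\kappa_n\in(0,1]$ such that*
$$
|\gamma_{\Lambda_k}^\tau\wedge\gamma_{\Lambda_k}^{\tau'}|\ge\kappa_n\quad\text{for all }\tau,\tau'\in\mathcal X_{k,n},
$$
*and*
$$
\delta_n:=\sup_k\sup_{\mu\in\mathcal G_\beta}\mu(\Omega\setminus\mathcal X_{k,n})\to0,\qquad n\to\infty .
$$

No relation between $\kappa_n$ and $\delta_n$ is required. The next proof adapts the one-step recursion in Section 3 of [11], with growing volumes in the role of the past.

**Theorem 3.2.** *Under Assumption 3.1, $\mathcal G_\beta$ is a singleton.*

*Proof.* Take $\mu,\mu'\in\mathcal G_\beta$ and put $p_k:=|\mu_{\Lambda_k}\wedge\mu'_{\Lambda_k}|$. This sequence decreases to some limit $p$. Fix $k$, $n$ and $\varepsilon>0$.

If $\tau=\tau'$ on $\Lambda_l\supset\Lambda_k$, then
$$
|W_{\Lambda_k}(\sigma,\tau)-W_{\Lambda_k}(\sigma,\tau')|\le2\sum_{i\in\Lambda_k,\ j\notin\Lambda_l}|J_{ij}| .
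$$
We may therefore choose $l>k$ such that $|\gamma_{\Lambda_k}^\tau\wedge\gamma_{\Lambda_k}^{\tau'}|\ge1-\varepsilon$ for all such pairs.

Couple $\tau\sim\mu$ and $\tau'\sim\mu'$ so that they agree on $\Lambda_l$ with probability $p_l$. With probability at least $1-p_l-2\delta_n$, they disagree on $\Lambda_l$ but both belong to $\mathcal X_{k,n}$. The marginals on $\Lambda_k$ are the averages of $\gamma_{\Lambda_k}^\tau$ and $\gamma_{\Lambda_k}^{\tau'}$, so
$$
p_k\ge p_l-\varepsilon+\kappa_n(1-p_l-2\delta_n)\ge p-\varepsilon+\kappa_n(1-p-2\delta_n).
$$
Letting $\varepsilon\to0$ and $k\to\infty$ gives $1-p\le2\delta_n$. Since $n$ is arbitrary, $p=1$ and $\mu=\mu'$. ∎

### 3.2 Blocks of spins in a random environment

This subsection is needed only for Theorem 2.5, whose hypotheses we assume here. Constants do not depend on $L$.

Let $\Lambda:=[-L,L]\cap\mathbb Z$ and $\nu:=\nu_\Lambda$. Divide $\Lambda$ into consecutive blocks of $\ell$ sites, the last one possibly shorter. An *edge* is a pair $e=\{B,B'\}$ of distinct blocks. Its length $|e|$ is the difference of their indices. Put $W_e:=W_{B,B'}$ and $v_e:=\sum_{i\in B,j\in B'}|i-j|^{-2\alpha}$. Then
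$$
v_e\le v:=\sum_{r\ge1}r^{1-2\alpha}\ \text{ for all }e,\qquad \sqrt{v_e}\le2^\alpha\ell^{1-\alpha}|e|^{-\alpha}\ \text{ if }|e|\ge2.\tag{2}
$$

We apply the Edwards–Sokal coupling [5] to blocks. Given the couplings and $\sigma\sim\nu$, open the edges independently, with probabilities $1-\exp(-2\beta\max\{W_e(\sigma),0\})$. A *cluster* is the union of the blocks in a connected component. The cluster containing site $i$ is denoted by $\mathcal C(i)$. We let $P$ and $E$ include this additional randomness.

In the joint weight of spins and edges, a closed edge contributes $e^{-\beta|W_e|}$ and an open one contributes $2\sinh(\beta|W_e|)1_{\{W_e>0\}}$. Consequently, *given the couplings and the open edges, the law of $\sigma$ is invariant under reversing all spins of any one cluster.*

**Lemma 3.3.** *There are $q_0<1$ and $C_0$, independent of $\ell$, such that every set $\mathcal E$ of edges satisfies*
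$$
P(\text{all }e\in\mathcal E\text{ are open})\le\prod_{e\in\mathcal E}q_e,\qquad q_e:=\begin{cases}q_0,&|e|=1,\\ C_0\ell^{1-\alpha}|e|^{-\alpha},&|e|\ge2.\end{cases}
$$

*Proof.* We first use a familiar decoupling device, compare [3, 7]. Let $\mathcal E'$ be a set of edges, and let $\nu'$ be the free measure with the couplings that occur in $W_e$, $e\in\mathcal E'$, set to zero. Jensen's inequality for the normalizing constant yields
$$
\frac{d\nu}{d\nu'}\le\prod_{e\in\mathcal E'}e^{\beta(W_e-\nu'(W_e))}.
$$
Condition on the remaining couplings and fix $\sigma$. The factors are then independent, and each has $L^2$-norm at most $\Gamma:=e^{4\beta^2v}$. By Fubini's theorem and the Cauchy–Schwarz inequality, any functions $\psi_e\ge0$ satisfy
$$
E\Big[\nu\Big(\prod_{e\in\mathcal E'}\psi_e(W_e)\Big)\Big]\le\prod_{e\in\mathcal E'}\Gamma\max_\sigma E^{1/2}\big[\psi_e(W_e(\sigma))^2\big].\tag{3}
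$$

Given the couplings and $\sigma$, the edge $e$ is open with probability at most $1-e^{-2\beta|W_e|}$. For $|e|\ge2$ we bound this by $2\beta|W_e|$. For $|e|=1$ we treat $\{|W_e|\le n\}$ as a small set:
$$
1-e^{-2\beta|W_e|}\le(1-e^{-2\beta n})+e^{-2\beta n}1_{\{|W_e|>n\}}.
$$
Expand the product over $\mathcal E$, and apply (3) to the non-constant factors of each term. Take $n:=2\Gamma\sqrt v$. Chebyshev's inequality and (2) give the claim, with $q_0=1-e^{-2\beta n}/2$ and $C_0=2^{\alpha+1}\beta\Gamma$. ∎

Fix $0<\theta<\alpha-1$. The *depth* of $i\in\Lambda$ is $d_i:=L+1-|i|$. Call $i$ *heavy* if $\#\mathcal C(i)>d_i^\theta$, and let $N$ be the number of heavy sites.

**Lemma 3.4.** *One can choose $\ell$, $\eta>1$ and $C$ so that, for all $L$,*
$$
E[\#\mathcal C(0)]\le C,\qquad P\big(\mathcal C(0)\not\subset[-L/2,L/2]\big)\le CL^{-\theta},\qquad E[\eta^N]\le C .
$$

*Proof.* Choose $\rho>1$ with $q:=\rho q_0<1$. For a tree $T$ of blocks, let $\#T$ be its number of edges and put $w(T):=\prod_{e\in T}\rho\,q_e|e|^\theta$. We claim that, for large $\ell$, there is $G$ with
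$$
\sum_{T\ni B}w(T)\le G\quad\text{for every block }B.\tag{4}
$$

The edges of length at least $2$ at any given block have total weight at most $\epsilon_\ell=O(\ell^{1-\alpha})$. Let $G_m$ be the maximum over $B$ of the sum in (4), restricted to $\#T\le m$.

The component of $B$ formed by the edges of $T$ of length one is an interval. It extends, say, $s$ steps to the left and $t$ steps to the right. Smaller trees are attached to its vertices by longer edges. Hence
$$
G_{m+1}\le\sum_{s,t\ge0}q^{s+t}\exp\big((s+t+1)\epsilon_\ell G_m\big).
$$
Take $x\in(1,1/q)$ and $G:=x/(1-qx)^2$. Choose $\ell$ so large that $e^{\epsilon_\ell G}\le x$. Since $G_0=1$, induction proves (4).

The cluster $\mathcal C(0)$ has a spanning tree $T$ of open edges. Its cardinality is at most $\ell(\#T+1)$ and its diameter is at most $\ell(\#T+1)\prod_{e\in T}|e|$. By Lemma 3.3 and (4), the mean cardinality and the $\theta$th moment of the diameter are bounded. This gives the first two assertions.

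Put $\eta:=\rho^{1/(2\ell)}$. In every cluster containing a heavy site, select one such site $i$ and a spanning tree $T_i$ of open edges. These trees are disjoint, $\ell(\#T_i+1)>d_i^\theta$, and $\eta^N\le\prod_i\rho^{(\#T_i+1)/2}$. Apply Lemma 3.3 to their union, sum over all possible selections, and then drop the disjointness requirement. By (4),
$$
E[\eta^N]\le\prod_{i\in\Lambda}\big(1+\rho\,G\,\eta^{-d_i^\theta}\big).
$$
Each depth occurs at most twice, so this product is bounded in $L$. ∎

## 4 Proofs of the main results

Assumption 2.1 is in force throughout. Our Lyapunov function is
$$
V_I(\tau)=V_I^\beta(\tau):=\beta\int|W_I(\sigma,\tau)|\,(\gamma_I^\tau+\nu_I)(d\sigma).
$$
It controls the entropy, and all of its level sets are small.

**Lemma 4.1.** *We have $\operatorname{Ent}(\gamma_I^\tau\mid\nu_I)\le V_I(\tau)$. If $n\ge1$ and $V_I(\tau),V_I(\tau')\le n$, then $|\gamma_I^\tau\wedge\gamma_I^{\tau'}|\ge e^{-5n}/2$.*

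*Proof.* Write $W:=W_I(\cdot,\tau)$. The entropy equals $\beta\gamma_I^\tau(W)-\log Z_I(\tau)$. Jensen's inequality gives $\log Z_I(\tau)\ge\beta\nu_I(W)$, whence the first claim.

Entropy is non-negative, so $\log Z_I(\tau)\le\beta\gamma_I^\tau(W)\le n$. Markov's inequality gives $\nu_I(\beta|W|>4n)\le1/4$. Thus $d\gamma_I^\tau/d\nu_I\ge e^{-5n}$ outside a set of $\nu_I$-measure at most $1/4$. The same holds for $\tau'$. ∎

Let $\mu\in\mathcal G_\beta$, and let $I,I'$ be disjoint finite sets. Both $\mu_I$ and the conditional law of $\sigma_I$ given $\sigma_{I'}$ are mixtures of the $\gamma_I^\tau$. Convexity of entropy and the chain rule therefore give
$$
\operatorname{Ent}(\mu_I\mid\nu_I)\le\mu(V_I),\qquad\operatorname{Ent}(\mu_{I\cup I'}\mid\nu_I\otimes\nu_{I'})\le\mu(V_I)+\mu(V_{I'}).\tag{5}
$$

The next lemma goes in the opposite direction, from entropy to energy. In it, both $U$ and $m$ may depend on all the couplings.

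**Lemma 4.2.** *Let $\mathcal E$ be a finite set of pairs $i<j$. Put $W:=\sum_{\mathcal E}J_{ij}\varphi_{ij}$ and $v:=\sum_{\mathcal E}c_{j-i}^2$. Let $m_0$ be a random probability on a finite set of spins containing those involved, independent of $(J_{ij})_{(i,j)\in\mathcal E}$. Let $U\ge0$ be an integrable random variable. Then there is a random variable $D$ with*
$$
E[D]\le\sqrt{2v(1+E[U])}
$$
*such that $m(|W|)\le D$ for every probability $m$ with $\operatorname{Ent}(m\mid m_0)\le U$.*

*Proof.* We may assume $v>0$. For $s>0$ put $F:=\log m_0(\cosh(sW))$. The entropy inequality gives
$$
s\,m(|W|)\le\operatorname{Ent}(m\mid m_0)+\log m_0(e^{s|W|})\le U+\log2+F .
$$

Introduce an auxiliary uniform sign $\epsilon$, so that $F$ is the logarithm of the average of $e^{s\epsilon W}$. The second derivative of $F$ in $J_{ij}$ is $s^2$ times a variance of $\epsilon\varphi_{ij}$, so it is at most $s^2$.

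Expand $F$ to second order around $J_{ij}=0$. By independence, the linear term has mean zero. Replacing $J_{ij}$ by $0$ therefore lowers $E[F]$ by at most $s^2c_{j-i}^2/2$. Doing this for each pair in turn gives $E[F]\le s^2v/2$.

Now take $D:=(U+\log2+F)/s$ with $s:=\sqrt{2(1+E[U])/v}$. ∎

Fix $b>0$. In case (a) of Theorem 2.3 let $\mathcal B:=\{b\}$, and in case (b) let $\mathcal B:=[0,b]$. Define
$$
U_I:=\sup\{\mu(V_I^\beta):\ \beta\in\mathcal B,\ \mu\in\mathcal G_\beta\}.
$$
This is a random variable. Indeed, by compactness and continuity it is the decreasing limit, as $\Lambda\uparrow\mathbb Z$, of the maximum over $(\beta,\tau)$ of the mean of $V_I^\beta$ in the volume $\Lambda$ with boundary condition $\tau$.

We come to the central estimate.

**Lemma 4.3.** *$E[U_I]$ is bounded uniformly over all intervals $I$ whose length is a power of two.*

*Proof.* Let $u(r)$ be the supremum of $E[U_I]$ over all intervals of length $r$ and over all arrays of couplings that satisfy Assumption 2.1 with the given $c_1,c_2,\dots$. Since $V_I\le2b\sum_{i\in I,j\notin I}|J_{ij}|$, we have $u(r)\le4bAr$. Hence
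$$
\Psi(r):=\sup_{k\ge0}\ \min\{1,r2^{-k}\}\,u(2^k)\le4bAr<\infty .\tag{6}
$$

Let $r$ be a power of two and $I=(x-r,x]\cap\mathbb Z$. For $\beta\in\mathcal B$ and $\mu\in\mathcal G_\beta$, put $\tilde\mu:=\nu_I\otimes\mu_{\mathbb Z\setminus I}$. Then
$$
\mu(V_I)=\beta\mu(|W_I|)+\beta\tilde\mu(|W_I|).\tag{7}
$$
We estimate the contribution of the pairs $i\in I$, $j>x$. The left side of $I$ is treated symmetrically.

*Step 1: splitting into scales.* The *scale* of such a pair is the least $k\ge0$ with $\max\{x-i+1,\,j-x\}\le2^k$. Let $W^{(k)}$ be the sum of $J_{ij}\varphi_{ij}$ over the pairs of scale $k$. It depends only on the spins in the intervals
$$
Q:=I\cap(x-2^k,x],\qquad Q':=(x,x+2^k],
$$
which have lengths $\min\{r,2^k\}$ and $2^k$.

A pair of scale $k$ has distance $j-i\in[2^{k-1},2^{k+1})$. At most $\min\{t,r\}$ pairs have any given distance $t$. With $a_{-1}:=0$, the parameter $v$ of Lemma 4.2 for $W^{(k)}$ thus satisfies
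$$
v_k\le2\min\{1,r2^{-k}\}\,(a_{k-1}^2+a_k^2).\tag{8}
$$

*Step 2: entropy at scale $k$.* Let $U_Q'$ be defined like $U_Q$, but for the array in which all couplings between $I$ and its complement are set to zero. That array also satisfies Assumption 2.1. It has the same free measure $\nu_Q$, and each of its Gibbs measures has marginal $\nu_I$ on $I$. So (5) shows that both $m=\mu_{Q\cup Q'}$ and $m=\tilde\mu_{Q\cup Q'}$ satisfy
$$
\operatorname{Ent}(m\mid\nu_Q^\beta\otimes\nu_{Q'}^\beta)\le U_Q+U_Q'+U_{Q'} .\tag{9}
$$

We need a reference measure that does not depend on $\beta$. Choose $N_k$ points of $\mathcal B$ such that every $\beta\in\mathcal B$ is within $b2^{-k}$ of one of them. We can take $N_k=1$ in case (a) and $N_k=2^k$ in case (b). Let $m_0$ be the average of $\nu_Q^{\beta'}\otimes\nu_{Q'}^{\beta'}$ over these points $\beta'$. It is independent of the couplings in $W^{(k)}$.

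Let $X$ be the sum of $|J_{ij}|$ over the pairs lying inside $Q$ or inside $Q'$. Then $E[X]\le2^{k+1}A$, and
$$
\nu_Q^\beta\otimes\nu_{Q'}^\beta\le N_k\exp(2b2^{-k}X)\,m_0,\qquad\beta\in\mathcal B .
$$
Together with (9), this gives $\operatorname{Ent}(m\mid m_0)\le U$, where
$$
U:=U_Q+U'_Q+U_{Q'}+\log N_k+2b2^{-k}X .
$$
The variable $U$ depends neither on $\beta$ nor on $\mu$, and
$$
E[U]\le2u(\min\{r,2^k\})+u(2^k)+\log N_k+4bA .
$$

*Step 3: closing the estimate.* By Lemma 4.2, (6) and (8), both $\mu(|W^{(k)}|)$ and $\tilde\mu(|W^{(k)}|)$ are bounded, simultaneously for all $\beta$ and $\mu$, by a random variable $D_k$ with
$$
E[D_k]\le2(a_{k-1}+a_k)\Big(\sqrt{3\Psi(r)}+\sqrt{1+4bA+\log N_k}\Big).
$$
These bounds are summable in $k$, in both cases (a) and (b). From (7) we obtain
$$
u(r)\le C\big(1+\sqrt{\Psi(r)}\big)\tag{10}
$$
for every power of two $r$, where $C$ depends only on $b$ and the sequence $(a_k)$.

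The definition of $\Psi$ implies $\min\{1,r/t\}\Psi(t)\le\Psi(r)$ for all $t>0$. Applying (10) at $t=2^k$ therefore yields
$$
\min\{1,r2^{-k}\}\,u(2^k)\le C\big(1+\sqrt{\Psi(r)}\big).
$$
Taking the supremum over $k$ gives $\Psi(r)\le C(1+\sqrt{\Psi(r)})$. Since $\Psi(r)$ is finite by (6), it follows that $u(r)\le\Psi(r)\le(1+C)^2$. ∎

*Proof of Theorem 2.3.* The case $\beta=0$ is trivial. Put $\Lambda_k:=(-2^k,2^k]\cap\mathbb Z$. By Lemma 4.3 and Fatou's lemma, $\liminf_kU_{\Lambda_k}<\infty$ almost surely. Freeze couplings with this property, and pass to a subsequence along which $U_{\Lambda_k}\le K$ for some $K<\infty$.

For any $\beta\in\mathcal B$, define $\mathcal X_{k,n}:=\{V_{\Lambda_k}^\beta\le n\}$. By Lemma 4.1 and Markov's inequality, Assumption 3.1 holds with $\kappa_n=e^{-5n}/2$ and $\delta_n\le K/n$. Theorem 3.2 shows that $\mathcal G_\beta$ is a singleton for every $\beta\in\mathcal B$. This proves (a). For (b), let $b$ run through the positive integers. ∎

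*Proof of Theorem 2.5.* We use the notation of Subsection 3.2, with $\ell$ and $\eta$ as in Lemma 3.4. For $i\in\Lambda$, put
$$
h_i=h_i(\tau):=\beta\sum_{j\notin\Lambda}J_{ij}\tau_j,\qquad\bar h_i:=\beta\sum_{j\notin\Lambda}|J_{ij}| .
$$
The $\bar h_i$ are independent of one another and of the clusters. Also $\sum_{j\notin\Lambda}|i-j|^{-\alpha}\le Cd_i^{1-\alpha}$.

*Upper bound.* We have $\gamma_\Lambda^\tau(\sigma_0)=\nu(\sigma_0e^{\sum h_i\sigma_i})/\nu(e^{\sum h_i\sigma_i})$. By symmetry, the denominator is at least $1$.

For a cluster $\mathcal C$ write $x_{\mathcal C}:=\sum_{i\in\mathcal C}h_i\sigma_i$. Averaging over independent reversals of the clusters turns the integrand of the numerator into
$$
\sigma_0\tanh(x_{\mathcal C(0)})\prod_{\mathcal C}\cosh(x_{\mathcal C}).
$$
For every $\tau$, the hyperbolic tangent is bounded in modulus by
$$
\Delta:=\min\Big\{1,\sum_{i\in\mathcal C(0)}\bar h_i\Big\}.
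$$
Lemma 3.4 gives $E[\Delta]\le CL^{-\theta}+CL^{1-\alpha}E[\#\mathcal C(0)]\le CL^{-\theta}$.

Fix $R\ge1$. In each $x_{\mathcal C}$, let $y$ be the part coming from the non-heavy sites of depth greater than $R$, and let $z$ be the rest. We have $\cosh(y+z)\le e^{y^2/2+|z|}$. By the Cauchy–Schwarz inequality, $y^2$ is at most the sum of $d_i^\theta h_i^2$ over the sites contributing to $y$. Hence, for every $\tau$, the product of the hyperbolic cosines is at most $Y_1Y_2Y_3$, where
$$
Y_1:=\exp\Big(\sum_{d_i\le R}\bar h_i\Big),\qquad Y_2:=\exp\Big(\sum_{d_i>R,\ i\text{ heavy}}\bar h_i\Big),\qquad Y_3:=e^{\Xi^2/2},
$$
$$
\Xi^2:=\sup_\tau\sum_{d_i>R}d_i^\theta h_i(\tau)^2 .
$$
We claim that, for any $p>1$, one can choose $R$ so that all three $E[Y_j^{3p}]$ are bounded in $L$.

By convexity, $E[e^{3p\bar h_i}]\le E[\exp(Cp\,d_i^{1-\alpha}|\xi_{01}|)]$. This is finite, which settles $Y_1$. For large $R$ it is at most $\eta$ whenever $d_i>R$. Conditioning on the clusters then gives $E[Y_2^{3p}]\le E[\eta^N]\le C$.

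For $Y_3$ we use Theorem 4.4.5 of [16]. It states that an $m\times m$ matrix with independent, centred entries of sub-Gaussian norm at most $K$ has operator norm at most $CK(\sqrt m+t)$ with probability at least $1-2e^{-t^2}$. In particular, its operator norm has sub-Gaussian norm at most $CK\sqrt m$.

For $i\in\Lambda$ and $j\notin\Lambda$, note that $t_{ij}:=\max\{d_i,|j|-L\}\le|i-j|$. Let $M_k$ be the matrix with entries $\beta d_i^{\theta/2}J_{ij}$ when $d_i>R$ and $2^k\le t_{ij}<2^{k+1}$, and with zeros elsewhere. It has at most $2^{k+2}$ non-zero rows and columns. Its entries have sub-Gaussian norm at most $C2^{k(\theta/2-\alpha)}$, and it vanishes unless $2^{k+1}>R$. Since
$$
\Xi\le\sum_k2^{(k+2)/2}\|M_k\|,
$$
the sub-Gaussian norm of $\Xi$ is at most $CR^{1+\theta/2-\alpha}$. This tends to $0$ as $R\to\infty$, which proves the claim.

By Hölder's inequality and $\Delta\le1$,
$$
E\Big[\sup_\tau|\gamma_\Lambda^\tau(\sigma_0)|\Big]\le E[\Delta Y_1Y_2Y_3]\le C\,(E[\Delta])^{1-1/p}\le CL^{-\theta(1-1/p)} .
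$$
It remains to take $\theta$ close to $\alpha-1$ and $p$ large.

*Lower bound.* For $j\notin\Lambda$, choose $\tau_j\in\{-1,1\}$ with $\tau_jJ_{0j}=|J_{0j}|$, taking $\tau_j=1$ if $J_{0j}=0$. Then $h_0=\bar h_0$. Summing out the other spins gives
$$
\gamma_\Lambda^\tau(\sigma_0)=\tanh(\bar h_0+g),\qquad|g|\le\beta\sum_{i\ne0}|J_{0i}| .
$$
Here $g$ depends only on the couplings inside $\Lambda$ and on $(h_i)_{i\ne0}$, and it is odd in the latter. Since the $\xi_{ij}$ are symmetric, $g$ is symmetric and independent of $\bar h_0$.

Choose $M$, independently of $L$, such that $P(|g|\le M)\ge1/2$. Then
$$
E[\gamma_\Lambda^\tau(\sigma_0)]=\tfrac12E\big[\tanh(g+\bar h_0)-\tanh(g-\bar h_0)\big]\ge\frac{E[\min\{\bar h_0,1\}]}{2\cosh^2(M+1)} .
$$
The numerator is positive for every $L$, and it is at least
$$
E[\bar h_0]-E[\bar h_0^2]\ge c'L^{1-\alpha}-CL^{2-2\alpha}
$$
for some $c'>0$. The lower bound follows. ∎

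## References

[1] J. Bricmont, J. L. Lebowitz and C.-E. Pfister. On the equivalence of boundary conditions. *J. Stat. Phys.*, 21:573–582, 1979.

[2] M. Campanino and A. C. D. van Enter. Weak versus strong uniqueness of Gibbs measures: a regular short-range example. *J. Phys. A*, 28:L45–L47, 1995.

[3] M. Campanino, E. Olivieri and A. C. D. van Enter. One dimensional spin glasses with potential decay $1/r^{1+\varepsilon}$. Absence of phase transitions and cluster properties. *Comm. Math. Phys.*, 108:241–255, 1987.

[4] F. J. Dyson. Existence of a phase-transition in a one-dimensional Ising ferromagnet. *Comm. Math. Phys.*, 12:91–107, 1969.

[5] R. G. Edwards and A. D. Sokal. Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm. *Phys. Rev. D*, 38:2009–2012, 1988.

[6] A. C. D. van Enter. One-dimensional spin glasses, uniqueness and cluster properties. *J. Phys. A*, 21:1781–1786, 1988.

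[7] A. C. D. van Enter and J. L. van Hemmen. Absence of phase transitions in certain one-dimensional long-range random systems. *J. Stat. Phys.*, 39:1–13, 1985.

[8] J. Fröhlich and B. Zegarliński. The high-temperature phase of long-range spin glasses. *Comm. Math. Phys.*, 110:121–155, 1987.

[9] A. Gandolfi, C. M. Newman and D. L. Stein. Exotic states in long-range spin glasses. *Comm. Math. Phys.*, 157:371–387, 1993.

[10] H.-O. Georgii. *Gibbs measures and phase transitions.* 2nd edition, De Gruyter, 2011.

[11] B. Gerencsér and M. Rásonyi. Invariant measures for multidimensional fractional stochastic volatility models. arXiv preprint, first version February 2020.

[12] K. M. Khanin. Absence of phase transitions in one-dimensional long-range spin systems with random Hamiltonian. *Theoret. and Math. Phys.*, 43:445–449, 1980.

[13] G. Kotliar, P. W. Anderson and D. L. Stein. One-dimensional spin-glass model with long-range random interactions. *Phys. Rev. B*, 27:602–605, 1983.

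[14] D. Ruelle. Statistical mechanics of a one-dimensional lattice gas. *Comm. Math. Phys.*, 9:267–278, 1968.

[15] D. Russo and J. Zou. Controlling bias in adaptive data analysis using information theory. *Proceedings of AISTATS*, 1232–1240, 2016.

[16] R. Vershynin. *High-dimensional probability.* Cambridge University Press, 2018.
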